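\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}^1}
\def\V{{\bf V}}
\def\g{\mathfrak g}
\def\m{\mathfrak m}
\def\z{\mathfrak z}
\def\fl{\mathfrak l}
\def\ft{\mathfrak t}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\cL{{\cal L}}
\def\cG{{\cal G}}
\def\cP{{\cal P}}
\def\cF{{\cal F}}
\def\ad{\operatorname{ad}}
\def\tr{\operatorname{tr}}
\def\Res{\operatorname{Res}}
\def\Aut{\operatorname{Aut}}
\def\gr{\operatorname{gr}}
\newcommand{\st}[2]{\par\medskip{\bf #1.} {\it #2}\par\medskip}
\newcommand{\hd}[1]{\par\medskip{\bf #1.}}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\baselineskip=15pt

\noindent{\LARGE\bf Classification of Lie brackets compatible\\[1mm]
with a semi-simple one}
\vskip1cm\hfill
\begin{minipage}{13cm}
{\bf Abstract}

We describe the Lie brackets compatible with an arbitrary complex
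semi-simple bracket. Each such pair defines a connection on the projective
line. We prove that this connection always has regular singularities and
rigid unitary monodromy, and that finitely many monodromies occur for a given
Lie algebra. The pair is recovered from the monodromy and from local data at
the singular points. Every pair contracts canonically to a standard one,
which is written explicitly in terms of multivalued functions. The elliptic
brackets of Odesskii and Sokolov are the only ones whose spectral curve is
connected and has positive genus.
\end{minipage}
\vskip1cm

\centerline{\Large\bf Introduction}
\medskip
Let $[\cdot,\cdot]_1$ and $[\cdot,\cdot]_2$ be Lie brackets on a
finite-dimensional complex vector space $\V$. One calls them compatible when
the Jacobi identity holds for all the operations
\begin{equation}\label{pen}
[\cdot,\cdot]_u=[\cdot,\cdot]_1+u\,[\cdot,\cdot]_2,\qquad u\in\C .
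\end{equation}
Such pairs supply commuting Hamiltonians through the Lenard--Magri scheme
\cite{BB}, integrable systems of chiral type \cite{GS1}, and solutions of
the classical Yang--Baxter equation \cite{GS2}.

Odesskii and Sokolov \cite{OS} asked for all brackets compatible with a fixed
semi-simple one. They built a family on $\oplus_{i=1}^m sl_n$ from
$\theta$-functions, and suggested that many other pairs should arise by
degenerating it and deforming the result.

So far this problem has been treated under extra hypotheses. Its associative
analogue, under a semi-simplicity assumption, leads to affine Dynkin
diagrams \cite{OS2}. Panasyuk \cite{Pan} studied the pairs that respect a
root decomposition and conjectured lists of them. The pairs constructed in
\cite{PY} have at most two degenerate members. For the closely related
generalized Yang--Baxter equation, Abedin \cite{A} proved that the underlying
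curve has genus at most one and that genus one gives only elliptic
solutions. The partial classifications in genus zero \cite{AMS} assume
invariance under a Cartan subalgebra.

Here we make no extra hypothesis. The answer has the following shape. Let
$\g$ be a semi-simple Lie algebra. Take points $u_1,\dots,u_p\in\C$,
automorphisms $\sigma_1,\dots,\sigma_p$ of a compact form of $\g$ with product
$1$, and subalgebras $\m_i\subset\g^{\sigma_i}$. Consider the multivalued
$\g$-valued functions $f(u)$ which have monodromy $\sigma_i$ around $u_i$,
tend to an element of $\m_i$ as $u\to u_i$, and have at most a simple pole at
infinity. Under explicit conditions on $\sigma_i$ and $\m_i$, the formula
$[f,g]=[f,g]_1+u\,[f,g]_2$ defines compatible brackets on the space of these
functions. We call such pairs standard. The main result says that {\it every}
pair with a semi-simple member contracts to a canonical standard pair, and is
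obtained from it by deforming the boundary conditions at the points $u_i$
independently of one another.

This is a classification in the same sense as that of rational solutions of
the Yang--Baxter equation \cite{BD,St}. It reduces the problem to a finite set
of discrete data, which we characterize but do not tabulate, and to a local
algebraic problem. The local problem often has only the standard solution. In
general it admits no finite list, as we show by an example.

Nothing in the definition of a compatible pair is unitary, and the main
difficulty is to find a source of positivity. We find it in the Fock space of
a loop algebra. The Jacobi identity forces the sum of two non-negative
operators on this space to have a vanishing matrix element, and we show that
each of them then vanishes separately. The argument is in the spirit of
Kostant's computation of the Laplacian \cite{Kos}.

Here is the plan. Section 1 gives the construction and states the
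classification. In Section 2 we attach a connection to any pair and prove that
its singularities are regular. Section 3 contains the positivity argument. In
Section 4 we prove that the monodromy is unitary and rigid, and complete the
proofs. Section 5 treats the elliptic brackets and decompositions of $\g$ into
two subalgebras.

\section{Compatible Lie brackets related to unitary\\ monodromy}

A {\it pencil} will mean a compatible pair whose second bracket is
semi-simple. We write $\g$ for $(\V,[\cdot,\cdot]_2)$ and $\kappa$ for Killing
forms. A number $u$ is {\it singular} if (\ref{pen}) is not semi-simple. There
are finitely many singular numbers.

Call $\sigma\in\Aut\g$ {\it unitary} if it preserves a compact real form or,
equivalently, is diagonalizable with eigenvalues of modulus one. Put
$\g_c=\ker(\sigma-e^{2\pi ic})$ for $c\in\R$, and $\fl=\g_0$. A unitary
$\sigma$ is {\it balanced} if
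\begin{equation}\label{bal}
\sum_{0<c<1}c\,\tr\,(\ad h|_{\g_c})=0\qquad\hbox{for all }h\in\fl .
\end{equation}
For instance, all involutions are balanced.

\st{Lemma 1}{Balanced automorphisms have finite order and form finitely many
conjugacy classes.}

{\bf Proof.} Up to conjugation, $\sigma=\sigma_0\exp(2\pi i\ad h)$. Here
$\sigma_0$ is a diagram automorphism and $h$ is a real element of a Cartan
subalgebra $\ft_0\subset\g^{\sigma_0}$. Take a basis of common eigenvectors in
$\g$, with weights $\alpha_j\in\ft_0^*$ and $\sigma_0$-eigenvalues
$e^{2\pi ir_j}$, $r_j\in\mathbb Q$. On $\ft_0$, condition (\ref{bal}) reads
$\kappa(h,\cdot)=\sum_j(\lfloor\alpha_j(h)+r_j\rfloor-r_j)\,\alpha_j$. So $h$
lies in a fixed lattice of rational points, and finitely many automorphisms
$\exp(2\pi i\ad h)$ occur, each of finite order. $\blacksquare$

\medskip
Let $\cL(\sigma)$ consist of the series $\sum a_ct^c$, $a_c\in\g_c$, with
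finitely many negative exponents. It is a semi-simple Lie algebra over
$\C((t))$, graded by the eigenspaces $\cL_c=\g_ct^c$ of $D=t\,d/dt$. The symbols
$\cL_{>0}$, $\cL_{\le0}$, etc.\ have their usual meaning.

A {\it lattice} is the $\C[[t]]$-span of a $\C((t))$-basis. An {\it order} is a
lattice closed under the bracket. Let $L$ be an order, and write
$D=t\,\partial_t+B(t)$ in a basis of $L$. We call $L$ {\it centered} if
\begin{equation}\label{cen}
\Res\ \tr\,(B\ad a)\,\frac{dt}{t}=0\qquad\hbox{for all }a\in L .
\end{equation}
This does not depend on the basis. We call $L$ {\it admissible} if it is
centered and
\begin{equation}\label{adm}
L+\cL_{\le0}=\cL(\sigma),\qquad L\cap\cL_{\le0}\subset\cL_0 .
\end{equation}
For an admissible order put
$$
\m=L\cap\cL_0\subset\fl,\qquad L^0=\m\oplus\cL_{>0}.
$$
Thus $L$ is the graph of a linear map $\cL_{>0}\to\cL_{\le0}/\m$ of finite rank,
subject to polynomial equations. The zero map gives $L^0$.

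Now fix distinct points $u_1,\dots,u_p\in\C$ and put $S=\{u_1,\dots,u_p\}$. Fix
also a standard system of paths from $\infty$ to the $u_i$, with a branch of
$\log(u-u_i)$ on each. A tuple $\sigma_1,\dots,\sigma_p\in\Aut\g$ with product
$1$ defines a flat bundle of Lie algebras on $\PP\setminus S$. Its sections are
multivalued $\g$-valued functions whose branch on the $i$-th path changes by
$\sigma_i$ around $u_i$. Put $\fl_i=\g^{\sigma_i}$ and $\z=\bigcap_i\fl_i$. We
consider collections $(\sigma_i,L_i)$ with the following properties:
\begin{itemize}
\item[(A)] the $\sigma_i$ are balanced, preserve a common compact real form,
and have product $1$;
\item[(B)] $\sum_i\dim\g/\fl_i=2\dim\g/\z$;
\item[(C)] each $L_i\subset\cL(\sigma_i)$ is an admissible order, and the natural
map $\z\to\bigoplus_i\fl_i/\m_i$ is bijective, where $\m_i=L_i\cap\cL_0$.
\end{itemize}
Condition (B) is cohomological rigidity in the sense of Katz \cite{Katz}.

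Denote by $\V_k$ the space of holomorphic sections of the flat bundle over
$\C\setminus S$ which have a pole of order at most $k$ at $\infty$, have
moderate growth at each $u_i$, and whose expansion in $t=u-u_i$ lies in $L_i$.
The pointwise bracket maps $\V_1\times\V_1$ to $\V_2$.

\st{Theorem 1}{{\rm(i)} If {\rm(A), (B), (C)} hold, then
$\V_2=\V_1\oplus u\V_1$, and the formula
\begin{equation}\label{br}
[f,g]=[f,g]_1+u\,[f,g]_2
\end{equation}
defines a pencil on $\V_1$. Its second bracket is isomorphic to $\g$, and its
singular numbers lie in $S$.

{\rm(ii)} Every pencil with these two properties is obtained in this way.

{\rm(iii)} Two collections give isomorphic pairs of brackets if and only if
they are conjugate under $\Aut\g$.}

The pencil is called {\it standard} if $L_i=L_i^0$ for all $i$.

\st{Theorem 2}{{\rm(i)} For a given $\g$, the tuples of non-trivial
automorphisms satisfying {\rm(A)} and {\rm(B)} form finitely many conjugacy
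classes.

{\rm(ii)} Under {\rm(A), (B), (C)}, all the Lie algebras $\m_i$ are reductive.
Conversely, if $\sigma$ is balanced and $\m\subset\fl$ is a reductive Lie
algebra, then $\m\oplus\cL_{>0}$ is admissible.

{\rm(iii)} The orders $e^{sD}L_i$, $s\in\R$, define a family of pencils. As
$s\to+\infty$, it converges to the standard pencil with the same $\sigma_i$ and
$\m_i$.

{\rm(iv)} If $\m_i=\fl_i$, then $L_i=L_i^0$. In particular, a pencil with $\z=0$
is standard, and is determined by $S$ and the monodromy.}

\hd{Remark 1} Conditions (A), (B), (C) do not involve the points $u_i$. Hence
the singular numbers of any pencil can be moved independently. The orders
interact only through the subalgebras $\m_i$.

\hd{Example 1} Let $\g=so_n$, $n\ge3$, and let $\sigma_1,\dots,\sigma_n$ be the
conjugations by the coordinate reflections. Then $\z=0$. With
$A={\rm diag}(u_1,\dots,u_n)$, the space $\V_1$ consists of the functions
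$(u-A)^{1/2}X(u-A)^{1/2}$, $X\in so_n$. We get the familiar bracket
$X(u-A)Y-Y(u-A)X$.

Now let the same reflections act on $so_{2n}$, and add
$\sigma_{n+1}=\sigma_1\cdots\sigma_n$. Both sides of (B) equal $3n^2-n$, and $\z$
is the second summand of $\fl_{n+1}=so_n\oplus so_n$. Take $\m_i=\fl_i$ for
$i\le n$, and let $\m_{n+1}$ be the diagonal. This gives a standard pencil on
$so_{2n}$ with $\z\ne0$.

\section{The canonical connection}

\subsection{Bundles of Lie algebras}

A {\it Lie bundle} is an algebraic vector bundle $\cG$ on $\PP$ with an
${\cal O}$-bilinear Lie bracket, whose fibre at $\infty$ is isomorphic to $\g$.
It is {\it acyclic} if $H^0(\cG)=H^1(\cG)=0$, that is, if it is a sum of copies
of ${\cal O}(-1)$.

A pencil defines an acyclic Lie bundle. Its sections are the $\V$-valued
functions of $u$ vanishing at $\infty$, with the bracket (\ref{pen}).
Conversely, let $\cG$ be acyclic and put $\V_k=H^0(\cG(k\infty))$. Then
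$\V_2=\V_1\oplus u\V_1$, and (\ref{br}) defines a pencil. The two constructions
are mutually inverse. This point of view is taken from \cite{BG,A}.

For $x\in\C$ put $t=u-x$. Let $L$ be the completed stalk of $\cG$ at $x$, let
$\cL=L[t^{-1}]$, and let $W\subset\cL$ be the subalgebra of sections over
$\PP\setminus\{x\}$. The bundle is acyclic if and only if $\cL=L\oplus W$.
Replacing $L$ by another order gives a new Lie bundle with the same $W$. We use
the invariant form $(a,b)=\Res\kappa(a,b)\,dt/t$ on $\cL$.

A {\it Lie connection} is a rational connection $\nabla$ on $\cG$ which is a
derivation of the bracket. Two Lie connections differ by $\ad A$, where $A$ is
a rational $\cG$-valued $1$-form. At each point put $D=t\nabla_{d/dt}$, with
$t=1/u$ at infinity. Then definition (\ref{cen}) makes sense at all points.

\st{Lemma 2}{An acyclic Lie bundle has a unique Lie connection for which all
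the stalks are centered. It has poles only at the singular numbers.}

{\bf Proof.} For non-singular $u$, Whitehead's lemma gives a unique operator
$R_u$ on $\V$ such that, for all $X,Y\in\V$,
\begin{equation}\label{Ru}
[X,Y]_2=[R_uX,Y]_u+[X,R_uY]_u-R_u[X,Y]_u,\qquad \tr\,(R_u\ad_uX)=0 .
\end{equation}
It is rational in $u$ and regular at non-singular points. By the first equation
$\nabla=d+R_u\,du$ is a Lie connection. By the second, the stalks at finite
points are centered. In the frame $X/u$ and the coordinate $1/u$, the matrix of
$\nabla$ solves (\ref{Ru}) with the two brackets interchanged. So $\nabla$ is
regular at $\infty$.

If all stalks are centered for $\nabla+\ad A$ as well, then $\kappa(A,\cdot)$ is
a regular map $\cG\to\Omega^1={\cal O}(-2)$. Hence $A=0$. $\blacksquare$

\medskip
We call $\nabla$ the {\it canonical connection}. For fixed $u$, the operator
$R_u$ is the principal operator of Panasyuk \cite{Pan}. Connections attached to
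acyclic bundles are also familiar from the theory of theta divisors \cite{BH}.

\subsection{Currents}

We recall some standard facts on the semi-infinite exterior power $\cF$ of
$\cL$; see \cite{KP,Tate}. Each lattice $\Lambda$ has a Pl\"ucker vector
$v_\Lambda\in\cF$, defined up to a factor. A subspace $W$ complementary to some
lattice has a covector $\psi_W$, and $\psi_W(v_\Lambda)\ne0$ if and only if
$\cL=\Lambda\oplus W$.

A differential operator $A$ on $\cL$ acts on $\cF$ by the Leibniz rule, up to an
additive constant. If $\pi$ is the projection onto $\Lambda$ along $W$, let
$\widehat A^\pi$ be the action normalized by
$\psi_W(\widehat A^\pi v_\Lambda)=0$. Then $\widehat A^\pi v_\Lambda=0$ if
$A\Lambda\subset\Lambda$, and $\psi_W\widehat A^\pi=0$ if $AW\subset W$. Moreover,
\begin{equation}\label{ord}
\widehat A^{\pi'}=\widehat A^\pi+\tr A(\pi-\pi'),\qquad
[\widehat A_1^{\pi},\widehat A_2^{\pi}]
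=\widehat{[A_1,A_2]}{}^{\pi}+\tr A_2[\pi,A_1].
\end{equation}
The traces exist because $\pi-\pi'$ and $[\pi,A_1]$ vanish on one lattice and
take values in another.

\st{Lemma 3}{Let $D$ be a derivation of $\cL$ with $[D,t]=t$. The operators
$\ad a$ have unique lifts $J(a)=J_D(a)$ to $\cF$, linear in $a$, such that
\begin{equation}\label{cur}
[J(a),J(b)]=J([a,b])+(Da,b).
\end{equation}
One has $J_{D+\ad\zeta}(a)=J_D(a)-(\zeta,a)$. An order $L$ is centered if and
only if $J(L)v_L=0$. If $D$ comes from the canonical connection of an acyclic
bundle, then $\psi_WJ(W)=0$.}

{\bf Proof.} Uniqueness follows from $\cL=[\cL,\cL]$. Choose a basis of an order
$L$, and let $\pi$ delete the negative powers of $t$ in this basis. Then
$\tr\,(\ad b\,[\pi,\ad a])=\Res\tr\,(d(\ad a)\ad b)$. Since
$\ad Da=t\,\partial_t\ad a+[B,\ad a]$, relation (\ref{cur}) holds for
\begin{equation}\label{Jf}
J(a)=\widehat{\ad a}{}^{\pi}-\Res\tr\,(B\ad a)\,\frac{dt}t .
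\end{equation}
This gives the formula for $J_{D+\ad\zeta}$ and the criterion. For the canonical
connection take a basis of $\V$. Then $\ker\pi=W$, and the last term of
(\ref{Jf}) vanishes by (\ref{Ru}). $\blacksquare$

\medskip
We write $\psi=\psi_W$. For the canonical connection, Lemma 3 implies
\begin{equation}\label{one}
\psi(J(a)w)=0\quad\hbox{for all }a\in\cL,\qquad
\hbox{if}\quad J(L')w=0\ \hbox{ and }\ \cL=L'\oplus W .
\end{equation}

Suppose now that $\cL$ is identified with some $\cL(\sigma)$. Denote $t\,d/dt$ by
$D_0$ and its currents by $J_0$. Let $\Pi$ be the projection onto $\cL_{\ge0}$
along $\cL_{<0}$. Formula (\ref{Jf}), for a homogeneous basis of $\cL_{\ge0}$,
gives
\begin{equation}\label{del}
\widehat{\ad a}{}^{\Pi}=J_0(a)-(\delta,a),\qquad
(\delta,h)=-\sum_{0<c<1}c\,\tr\,(\ad h|_{\g_c})\quad(h\in\cL_0).
\end{equation}
Here $\delta$ is a central element of $\cL_0$, and $\sigma$ is balanced if and
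only if $\delta=0$.

The {\it energy} $E=-\widehat D_0^{\,\Pi}$ is diagonalizable, with non-negative
eigenvalues and finite-dimensional eigenspaces. It satisfies
$[E,J_0(a)]=-J_0(D_0a)$. Its kernel $\cF_0$ is the exterior algebra of $\cL_0$
wedged with $v_{\cL_{>0}}$. An element $h\in\cL_0$ acts on $\cF_0$ by
$J_0(h)=\ad h+(\delta,h)$.

\subsection{Regularity}

\st{Proposition 1}{The canonical connection has regular singularities.}

{\bf Proof.} Fix $x$. The automorphism group of $L$ is bounded, so it fixes a
point of the Bruhat--Tits building of $\cL$ \cite{BT}; compare \cite{St}. The
filtration of $\cL$ attached to this point is $\cL_{\ge c}$ for some
identification $\cL=\cL(\sigma)$. It is preserved by $\exp(s\ad a)$ for $a\in L$.
Hence $L\subset P:=\cL_{\ge0}$. Choose $N\ge1$ with $t^NP\subset L$.

Let $\cal C$ be the set of Lie connections for which all stalks away from $x$ are
centered and $D=D_0+\ad\zeta$ with $(\zeta,t^NP)=0$. By the residue theorem, the
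functional $(\zeta,\cdot)$ on $W$ is the same for all of them. Since $P+W=\cL$,
restriction of $(\zeta,\cdot)$ to $P$ embeds $\cal C$ as an affine subspace of
$(P/t^NP)^*$.

Let $L'$ be an order complementary to $W$, with $t^NP\subset L'\subset P$. By
(\ref{one}), the canonical connection of the corresponding bundle has
\begin{equation}\label{zeta}
(\zeta,a)=\psi(J_0(a)v_{L'})/\psi(v_{L'}).
\end{equation}
It lies in $\cal C$, because for $a\in t^NP$ the operator $J_0(a)$ preserves the
line $\C v_{L'}$ and lowers the energy.

Let $\mathsf A$ be the automorphism group of the Lie bundle obtained by replacing
$L$ by $P$. It is an algebraic group and permutes the orders $L'$ just described.
Its Lie algebra contains $\ad(P\cap W)$, and $P=(P\cap W)\oplus L$. Consider
$$
L'=\exp(\ad Y)\exp(\ad h)\,L,\qquad Y\in\cL_{>0},\quad h\in\cL_0 ;
$$
only finitely many components of $Y$ matter. For small $Y,h$ this order lies in
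$\mathsf AL$, so its connection lies in $\mathsf A\nabla$. By analytic
continuation, the connection (\ref{zeta}) lies in the closure of
$\mathsf A\nabla$ for all $Y,h$ with $\psi(v_{L'})\ne0$.

The enveloping algebra $U$ of $\bigoplus_{c\ge0}\cL_c$ is graded and acts on $\cF$
through $J_0$. Let $d$ be the largest degree with $\psi(U_dv_L)\ne0$. By the
Poincar\'e--Birkhoff--Witt theorem we can choose $Y=\sum Y_c$ and $h$ so that the
degree $d$ part of $e^Ye^h$ has a non-zero matrix element between $\psi$ and
$v_L$. Replace $Y$ by $\sum\varepsilon^{-c}Y_c$ and let $\varepsilon\to+0$. The
denominator in (\ref{zeta}) has exact order $\varepsilon^{-d}$. For $a\in\cL_c$
with $c\ge0$, the numerator has order at most $\varepsilon^{c-d}$, and its
product with $\varepsilon^d$ has a limit. So the connections converge in $\cal C$
to some $\nabla'$ with $\zeta\in\cL_{\ge0}$. The operator $D'$ preserves $P$, and
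$\nabla'$ has a regular singularity at $x$.

Since $\nabla'$ lies in the closure of $\mathsf A\nabla$, there is
$\alpha\in\mathsf A(\C((\varepsilon)))$ with
$\alpha\nabla\alpha^{-1}\to\nabla'$. The modules $\cL[[\varepsilon]]$ and
$\alpha^{-1}\cL[[\varepsilon]]$ are $D$-invariant and commensurable. Their
reductions modulo $\varepsilon$ are the differential modules $(\cL,D)$ and
$(\cL,D')$. By the Brauer--Nesbitt argument, these reductions have the same
composition factors. Regularity is inherited by subquotients and extensions, so
$(\cL,D)$ is regular. $\blacksquare$

\section{Local structure of a pencil}

\st{Proposition 2}{Let $\cG$ be acyclic and let $D$ come from its canonical
connection at $x\in\C$. Then $(\cL,D)\cong(\cL(\sigma),t\,d/dt)$ with $\sigma$
balanced, and the order $L$ is admissible. The function $\psi(e^{sE}v_L)$ does
not depend on $s$.}

The proof requires two lemmas. In both, $\cL=\cL(\sigma)$ with $\sigma$ unitary.

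Let $X\mapsto-X^*$ be the conjugation of $\g$ in a $\sigma$-invariant compact
form, and put $(Xt^c)^*=X^*t^{-c}$. The form $(a,b^*)$ on $\bigoplus\cL_c$ is
positive definite, $\Pi$ is an orthogonal projection, and $\delta^*=\delta$. Hence
$\cF$ has a positive Hermitian form for which $J_0(a^*)$ is adjoint to $J_0(a)$.
Let $e_j\in\cL_{c_j}$ be an orthonormal basis. The Sugawara-type operator
$$
Q=\sum_{c_j=0}J_0(e_j^*)J_0(e_j)+2\sum_{c_j>0}J_0(e_j^*)J_0(e_j)
$$
commutes with $E$ and is non-negative. Its kernel is annihilated by $J_0(\cL_0)$.

\st{Lemma 4}{{\rm(a)} One has $[Q,J_0(a)]=-J_0(3D_0a+[\delta,a])$.

{\rm(b)} Suppose that the canonical connection has $D=D_0+\ad\zeta$ with
$\zeta\in\cL_0$, and put $J=J_D$. Let $L'$ be a centered order complementary to
$W$. If $J(L')w=0$ and $\psi(w)\ne0$, then
\begin{equation}\label{key}
\frac{\psi(Qw)}{\psi(w)}+\frac{\psi(Ev_{L'})}{\psi(v_{L'})}
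=2(\zeta,\zeta)-(\delta,\zeta).
\end{equation}}

{\bf Proof.} For a projection $\pi$ onto a lattice, put
$$
C_\pi=\sum_j\Big(J(e_j^*)J(\pi e_j)+J(e_j-\pi e_j)J(e_j^*)\Big).
$$
This sum is finite on each vector. If an operator $T$ vanishes on one lattice and
takes values in another, then (\ref{cur}) gives
\begin{equation}\label{tau}
\sum_j[J(e_j^*),J(Te_j)]=J(\tau_T)-\tr DT,\qquad
(\tau_T,b)=-\tr\,(\ad b\;T),
\end{equation}
where $\tau_T=\sum_j[e_j^*,Te_j]$.

(a) Use these formulas with $D=D_0$, so that $C_\Pi=Q$, and let $a$ be
homogeneous. The central terms of (\ref{cur}) contribute $2J_0(D_0a)$ to
$[J_0(a),Q]$. By the invariance of $\sum e_j^*\otimes e_j$, the other terms add up
to (\ref{tau}) with $T=[\ad a,\Pi]$. Here $\tr D_0T=0$ by degree. By (\ref{ord}),
$(\tau_T,b)$ is the cocycle of the lifts $\widehat{\ad a}{}^{\Pi}$. By (\ref{del})
these lifts are the currents of $D_0+\ad\delta$. So $\tau_T=D_0a+[\delta,a]$.

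(b) Let $\pi$ be the projection onto $L'$ along $W$, and normalize $\psi(w)=1$.
Since $J(L')w=0$ and $\psi J(W)=0$, we have $\psi(C_\pi w)=0$. The difference
$C_\pi-C_\Pi$ is (\ref{tau}) with $T=\pi-\Pi$. Together with (\ref{one}), this
gives
$$
\psi(C_\Pi w)=\tr D_0(\pi-\Pi)+\tr\,\big(\ad\zeta\,(\pi-\Pi)\big).
$$
We have $C_\Pi=Q-2J_0(\zeta)+(\zeta,\zeta)$ and $J_0(\zeta)=J(\zeta)+(\zeta,\zeta)$.
So the left side is $\psi(Qw)-(\zeta,\zeta)$. By (\ref{ord}),
$\tr A(\pi-\Pi)=\psi(\widehat A^{\,\Pi}v_{L'})/\psi(v_{L'})$. Hence the first
trace on the right is $-\psi(Ev_{L'})/\psi(v_{L'})$. The second is
$(\zeta,\zeta)-(\delta,\zeta)$, by (\ref{del}) and (\ref{one}). $\blacksquare$

\st{Lemma 5}{Let $L$ be an order centered for $D_0$. It is admissible if and only
if the component $v^0$ of $v_L$ in $\cF_0$ is non-zero. In this case
$e^{sD_0}L\to L^0$ as $s\to+\infty$, the order $L^0$ is centered, and
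$v^0=v_{L^0}$. For balanced $\sigma$, an order $\m\oplus\cL_{>0}$ is centered if
and only if $\m$ is unimodular.}

{\bf Proof.} The orders $e^{sD_0}L$ are centered and have the vectors
$e^{-sE}v_L$. They lie in a finite-dimensional Grassmannian. They converge to the
graded order whose component of degree $c$ is the projection of
$L\cap\cL_{\le c}$ to $\cL_c$. The limit is centered, and its vector is the
component of $v_L$ of lowest energy. This energy is zero exactly when
$L\cap\cL_{<0}=0$ and $L+\cL_{\le0}=\cL$.

Assume these two equalities and let $a\in L\cap\cL_{\le0}$. Then $D_0a\in\cL_{<0}$
is orthogonal to $\cL_{\le0}$. It is also orthogonal to $L$, by (\ref{cur}) and
$J_0(L)v_L=0$. So $D_0a=0$, which gives (\ref{adm}). The last assertion follows
from the action of $J_0(\cL_0)$ on $\cF_0$ and from $J_0(\cL_{>0})\cF_0=0$.
$\blacksquare$

\hd{Proof of Proposition 2} By Proposition 1, $\cL$ is the completed sum of the
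finite-dimensional generalized eigenspaces of $D$. Let $D_0$ act on each of them
by the real part of the eigenvalue. Then $D_0$ is a derivation, and
$(\cL,D_0)\cong(\cL(\sigma),t\,d/dt)$ with $\sigma$ unitary. The derivation
$D-D_0$ is $\C((t))$-linear and commutes with $D_0$, so $D=D_0+\ad\zeta$ with
$\zeta\in\cL_0$. The eigenvalues of $\ad\zeta$ are purely imaginary. Therefore
$(\zeta,\zeta)\le0$, and $(\delta,\zeta)$ is purely imaginary by (\ref{del}). So
the right side $\mu$ of (\ref{key}) has ${\rm Re}\,\mu\le0$.

Normalize $v=v_L$ by $\psi(v)=1$, and put
$$
f_E(s)=\psi(e^{sE}v),\qquad f_Q(s)=\psi(e^{sQ}v).
$$
Both functions are finite linear combinations of exponentials $e^{\lambda s}$ with
$\lambda\ge0$.

Consider the orders $L(s,r)=\exp(-sD_0+r\ad\delta)L$, with the vectors
$v(s,r)=e^{sE+rJ_0(\delta)}v$. The operators $D_0$ and $\ad\delta$ annihilate
$\zeta$, so these orders are centered for $D$. For small $s,r$ they are
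complementary to $W$. Then (\ref{one}) gives
$\partial_r\log\psi(v(s,r))=(\zeta,\delta)$, whence
$$
\psi(v(s,r))=e^{r(\zeta,\delta)}f_E(s).
$$
By Lemma 4(a), the vector $w=e^{sQ}v$ is annihilated by $J(L(3s,-s))$. Apply
(\ref{key}) to this vector and this order. For small $s$ we get
$$
\frac{f_Q'(s)}{f_Q(s)}+\frac{f_E'(3s)}{f_E(3s)}=\mu,\qquad\hbox{that is,}\qquad
f_Q(s)^3f_E(3s)=e^{3\mu s}.
$$
Compare the largest and the smallest exponents in this product. We find that
$f_Q=e^{\lambda_1s}$ and $f_E=e^{\lambda_2s}$, where $\lambda_1,\lambda_2\ge0$ and
$\lambda_1+\lambda_2=\mu$. Since ${\rm Re}\,\mu\le0$, it follows that
\begin{equation}\label{const}
f_Q\equiv f_E\equiv1 .
\end{equation}

For $a\in\cL_0$, formula (\ref{one}) now gives $\psi(J_0(a)e^{sQ}v)=(\zeta,a)$ for
small $s$, hence for all $s$. As $s\to-\infty$, the vector $e^{sQ}v$ tends to an
element of $\ker Q$, so the left side tends to zero. Thus $\zeta=0$ and $D=D_0$.

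Next, $f_E\equiv1$ gives $\psi(v^0)=1$. By Lemma 5, $L$ is admissible, and $L^0$ is
a centered order complementary to $W$. The acyclic bundle with the stalk $L^0$ has
the same canonical connection, so (\ref{const}) holds for $v^0$ too. Therefore
$\cF_0\cap\ker Q\ne0$. The operator $J_0(\delta)$ vanishes on $\ker Q$ and acts on
$\cF_0$ as the scalar $(\delta,\delta)=(\delta,\delta^*)$. Hence $\delta=0$.
$\blacksquare$

\st{Lemma 6}{Let a Lie bundle $\cG$ have a Lie connection regular outside $S$.
Suppose that at each $u_i$ one has $(\cL,D)\cong(\cL(\sigma_i),t\,d/dt)$ with
$\sigma_i$ unitary, and that the stalk $L_i$ is admissible. Let $\cG^0$ be the
bundle with the stalks $L_i^0$. Then $\cG$ is acyclic if and only if $\cG^0$ is.}

{\bf Proof.} We change one stalk at a time. Suppose that one of the orders $L$,
$L^0$ is complementary to $W$. The function $\psi(e^{sE}v_L)$ equals $\psi(v_L)$ at
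$s=0$ and tends to $\psi(v_{L^0})$ as $s\to-\infty$. So it is not identically zero,
and some $e^{-sD}L$ is complementary to $W$. All stalks of the corresponding acyclic
bundle are centered, so the given connection is its canonical one. By Proposition 2
the function is constant. Hence both $L$ and $L^0$ are complementary to $W$.
$\blacksquare$

\st{Lemma 7}{If $\sigma$ has finite order and an admissible order $L$ contains
$\fl$, then $L=\cL_{\ge0}$.}

{\bf Proof.} Let $\ft_0$ be a Cartan subalgebra of $\fl$. Its centralizer $\ft$ in
$\g$ is a Cartan subalgebra of $\g$; see \cite[Chapter 8]{Kac}. Since
$\ft_0\subset L$, the order is the sum of its intersections with the weight spaces
$\cL^\alpha$ of $\ft_0$. For $a\in L$, the eigenvalues of $\ad a$ are integral over
$\C[[t]]$. So $L\cap\cL^0\subset\cL_{\ge0}$, and (\ref{adm}) gives
$L\cap\cL^0=\cL^0_{\ge0}$.

The roots of $\ft$ that restrict to a given $\alpha\ne0$ lie in an open half-space,
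and their differences are not roots. They are therefore linearly independent. A
$\sigma$-orbit of length $e$ among them contributes to $\cL^\alpha$ a
one-dimensional space over $\C((t^{1/e}))$ with a homogeneous generator. By linear
independence, $\cL^0_{\ge0}$ acts on $\cL^\alpha$ as the whole product of the rings
$\C[[t^{1/e}]]$. All lattices invariant under this product are graded. Thus $L$ is
graded, and $L=L^0=\cL_{\ge0}$. $\blacksquare$

\section{Structure of the monodromy}

Consider a flat bundle of Lie algebras on $\PP\setminus S$ whose local monodromies
$\sigma_i$ are balanced. Let $\cP$ and $\cP_+$ be its extensions to $\PP$ with the
stalks $\cL_{\ge0}$ and $\cL_{>0}$ at the points of $S$. The residues of the
connection on $\cP$ have the eigenvalues $c\in[0,1)$, with multiplicities
$\dim\g_c$. Since $\dim\g_c=\dim\g_{1-c}$, we get
\begin{equation}\label{chi}
\chi(\cP)=\dim\g-\frac12\sum_i\dim\g/\fl_i .
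\end{equation}
The Killing form and Serre duality give
\begin{equation}\label{serre}
H^0(\cP_+\otimes\Omega^1(S))=H^1(\cP)^* .
\end{equation}
For a collection of admissible orders there is an exact sequence
\begin{equation}\label{seq}
0\to\cG^0\to\cP\to\bigoplus_i\fl_i/\m_i\to0 .
\end{equation}

The filtrations $\cL_{\ge c}$ make $\cP$ a parabolic bundle of degree zero. Its
weights are rational by Lemma 1. We use the following facts on parabolic bundles
with rational weights \cite{MS,Bis,Sim}. Tensor products and duals of semi-stable
bundles are semi-stable. Semi-stable bundles of degree zero form a Tannakian
category, with the fibre at $\infty$ as a fibre functor. The semi-simple objects of
this category are the canonical extensions of unitary flat bundles, and morphisms
between them are flat.

\st{Proposition 3}{For any pencil with singular numbers in $S$, the monodromy of
the canonical connection and the stalks $L_i$ satisfy {\rm(A), (B), (C)}.}

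We begin with a lemma from linear algebra.

\st{Lemma 8}{Let a reductive Lie algebra $\fl$ be the vector direct sum of two
unimodular subalgebras $\z$ and $\m$. Suppose that $\ad h$, $h\in\fl$, is
diagonalizable over $\R$, and let $F^s\fl$ be the sum of its eigenspaces with
eigenvalues at least $s$. For the induced filtration of $\z$ one has
$$
\nu(\z):=\sum_s s\dim\gr^s\z\le0 .
$$
The same holds for $\m$, and $\m$ is a reductive Lie algebra.}

{\bf Proof.} Let $v_\z$ and $v_\m$ be the Pl\"ucker vectors. An element of the
adjoint group close to the identity has the form $\exp(\ad X)\exp(\ad Y)$ with
$X\in\m$, $Y\in\z$. By unimodularity, $gv_\z\wedge v_\m$ is a non-zero constant
near the identity, and hence on the whole group. All $h$-weights of $v_\z$ are at
least $\nu(\z)$. If $\nu(\z)>0$, then $e^{-r\ad h}v_\z\to0$ as $r\to+\infty$, a
contradiction. By symmetry $\nu(\m)\le0$.

The ideal $\mathfrak r=[\m,{\rm rad}\,\m]$ of $\m$ consists of nilpotent elements
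of $[\fl,\fl]$. By \cite{BoT}, some parabolic subalgebra contains $\m$ and has
$\mathfrak r$ in its nilradical. If $\mathfrak r\ne0$, a grading element of this
parabolic subalgebra gives $\nu(\m)>0$. So $\mathfrak r=0$. $\blacksquare$

\hd{Proof of Proposition 3} {\it Step 1.} By Proposition 2, the $\sigma_i$ are
balanced and the $L_i$ are admissible. By Lemma 6, $\cG^0$ is acyclic. Then
(\ref{seq}) shows that $H^1(\cP)=0$ and $H^0(\cP)\cong\bigoplus\fl_i/\m_i$. The
connection maps $\cP$ to $\cP_+\otimes\Omega^1(S)$, which has no global sections by
(\ref{serre}). So all global sections of $\cP$ are flat, and $H^0(\cP)=\z$. This
proves (C), and (B) follows from (\ref{chi}). It remains to show that the monodromy
preserves a Hermitian metric. Its closure is then compact and preserves a compact
form of $\g$.

{\it Step 2.} The algebras $\m_i$ are unimodular by Lemma 5. We claim that $\z$ is
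unimodular too. For $Y\in\z$, the generalized eigenbundles $\cP_\lambda$ of $\ad Y$
are flat direct summands of $\cP$, and $H^1(\cP_\lambda)=0$. Computing their degrees
from the residues and using (\ref{bal}), we get
$$
\tr\,(\ad Y|_\z)=\sum_\lambda\lambda\,\chi(\cP_\lambda)
=\tr\ad Y-\sum_i\sum_{0<c<1}c\,\tr\,(\ad Y|_{\g_c(\sigma_i)})=0 .
$$
So Lemma 8 applies to $\fl=\bigoplus\fl_i$, the diagonal copy of $\z$, and
$\m=\bigoplus\m_i$.

{\it Step 3.} Let $F^s$, $s\in\R$, be a finite decreasing filtration of $\cP$ by
subbundles. Suppose that at the generic point
\begin{equation}\label{fil}
[F^r,F^s]\subset F^{r+s},\qquad (F^s)^\perp=F^{>-s}.
\end{equation}
We claim that
\begin{equation}\label{ineq}
\sum_s s\,{\rm pardeg}\,\gr^s\cP\le-\int_\R\dim H^1(F^s)\,ds .
\end{equation}
The leading coefficients of the sections of $F^s$ at $u_i$ span a
$\sigma_i$-invariant subspace $\bar F^s\subset\g$ of dimension ${\rm rk}\,F^s$.
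These subspaces again satisfy (\ref{fil}). Take the operation $*$ attached to a
$\sigma_i$-invariant compact form. The intersections $\bar F^s\cap(\bar F^{-s})^*$
form a $\sigma_i$-invariant Lie grading of $\g$ which splits $\bar F$. It is given
by the eigenspaces of $\ad h_i$ for some $h_i\in\fl_i$.

The parabolic weights at $u_i$ contribute $\sum_c c\tr\,(\ad h_i|_{\g_c})=0$ to the
left side of (\ref{ineq}). Also $\sum s\,{\rm rk}\gr^s\cP=0$. So the left side
equals $\sum s\,\chi(\gr^s\cP)$. Filter $\fl$ by $h=(h_1,\dots,h_p)$. Then
$H^0(F^s)\subset\z\cap F^s\fl$, and therefore
$$
\chi(F^s)\le\dim(\z\cap F^s\fl)-\dim H^1(F^s),
$$
with equality for $|s|$ large. Integrating over $s$ gives
$\sum s\,\chi(\gr^s\cP)\le\nu(\z)-\int\dim H^1(F^s)\,ds$. Lemma 8 now implies
(\ref{ineq}).

{\it Step 4.} The parabolic Harder--Narasimhan filtration of $\cP$, indexed by the
slopes, satisfies (\ref{fil}). For it the left side of (\ref{ineq}) is
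$\sum s^2\,{\rm rk}\gr^s\cP$. Hence $\cP$ is semi-stable.

Let $\Gamma\subset\Aut\g$ be the Tannaka group of $\cP$, and let $\mathfrak u$ be
the Lie algebra of its unipotent radical. By \cite{BoT}, $\mathfrak u$ lies in the
nilradical of a $\Gamma$-invariant parabolic subalgebra. The standard
$\mathbb Z$-filtration of $\g$ attached to this subalgebra is $\Gamma$-invariant. So
it gives a filtration (\ref{fil}) of $\cP$ by subbundles of parabolic degree zero.
By (\ref{ineq}), $H^1(F^1)=0$.

The grading element in $\gr^0\g$ is $\Gamma$-invariant, so it is a global section of
$\gr^0\cP$. It lifts to a global section of $F^0$. This lift is a $\Gamma$-invariant
element $h\in\g$ acting on $\gr^s\g$ as the scalar $s$. Now $\mathfrak u$ commutes
with $h$ and lies in $F^1\g$, so $\mathfrak u=0$. Thus $\cP$ is a semi-simple object.

{\it Step 5.} It follows that $\cP$ carries a unitary connection $\nabla'$, and the
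bracket is flat for $\nabla'$. At each $u_i$, both $D$ and $D'$ act on
$\cL_{\ge c}/\cL_{>c}$ as the scalar $c$. Hence $\nabla'-\nabla=\ad A$ with
$A\in H^0(\cP_+\otimes\Omega^1(S))$. This space is zero by (\ref{serre}), so
$\nabla=\nabla'$. $\blacksquare$

\hd{Proof of Theorem 1} (i) Let $\cG$ be the extension of the flat bundle with the
stalks $L_i$. The squared norm of a global section of $\cP$ is bounded and
subharmonic on $\PP\setminus S$. So it is constant, and the section is flat. Thus
$H^0(\cP)=\z$. By (B) and (\ref{chi}), $H^1(\cP)=0$. By (C) and (\ref{seq}), $\cG^0$
is acyclic. By Lemma 6, so is $\cG$. Since $\V_k=H^0(\cG(k\infty))$, the claim
follows from Section 2.1.

(ii) This is Proposition 3, combined with the correspondence of Section 2.1.

(iii) By Lemma 2, the flat connection used in (i) is the canonical one. So every
isomorphism of the Lie bundles is flat. It is therefore given by an automorphism of
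$\g$ that conjugates one collection to the other. The converse is clear.
$\blacksquare$

\hd{Proof of Theorem 2} (i) By (B), at most $2\dim\g$ of the $\sigma_i$ are
non-trivial. By Lemma 1, there are finitely many choices for their conjugacy
classes. Fix the classes and consider the variety of tuples with product $1$. The
differential of the product map has rank $\dim\g/\z$. So (B) says that the Zariski
tangent space at our tuple has the same dimension as its conjugation orbit. The
orbit is therefore open, and a variety contains finitely many open orbits.

(ii) The first assertion follows from Lemma 8 and Step 2 above. The second follows
from Lemma 5.

(iii) The orders $e^{sD}L_i$ are admissible, have the same $\m_i$, and converge to
$L_i^0$. All the corresponding bundles, including the limit, are acyclic. So $\V_1$
and its two brackets vary continuously, once $\V_1$ is identified with $\g$ by the
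leading coefficient at infinity.

(iv) This is Lemma 7. If $\z=0$, then (C) forces $\m_i=\fl_i$. $\blacksquare$

\section{Elliptic brackets and other consequences}

The monodromy of a pencil permutes the simple ideals of $\g$. It thus defines a
branched covering of $\PP$, which we call the {\it spectral curve}. For solutions of
the generalized Yang--Baxter equation, the analogue of the next statement is due to
Abedin \cite{A}.

\st{Theorem 3}{Each component of the spectral curve has genus $0$ or $1$. If the
curve is connected and has genus $1$, then the pencil is one of the elliptic pencils
on $\oplus_{i=1}^m sl_n$ constructed in {\rm\cite[Section 1]{OS}}.}

{\bf Proof.} A component of genus $\gamma$ carries, outside finitely many points
$y$, a unitary flat bundle with simple fibre $\g'$ and local monodromies $\sigma_y$.
Its locally bounded sections form a direct summand $\cP'$ of $\cP$. Since
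$H^1(\cP')=0$, the Riemann--Roch theorem gives
$$
\dim H^0(\cP')=(1-\gamma)\dim\g'-\frac12\sum_y\dim\g'/(\g')^{\sigma_y}.
$$
So $\gamma\le1$. If $\gamma=1$, then all $\sigma_y$ are trivial and there are no
flat sections. The bundle is then given by two commuting unitary automorphisms
without a common fixed vector. They generate a finite group, since the Lie algebra
of its closure is fixed by both. By \cite{BD}, $\g'=sl_n$, and the automorphisms are
conjugations by matrices with ${\bf a}^n={\bf b}^n=1$ and
${\bf ba}=e^{2\pi ik/n}{\bf ab}$, where $k$ is prime to $n$.

If the curve is connected, then $\z=0$, and the pencil is standard by Theorem 2.
With a suitable origin on the curve, the covering is $u=\mu_2/\mu_1$ for two
$\theta$-functions of order $m$ without common zeros. Multiplication by $\mu_1$
identifies $\V_1$ with the space of $sl_n$-valued $\theta$-functions used in
\cite{OS}. It turns (\ref{br}) into $[f,g]=\mu_1[f,g]_1+\mu_2[f,g]_2$, which is the
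definition given there. $\blacksquare$

\medskip
The next result says that every splitting of $\g$ into two subalgebras is a
deformation of a triangular one.

\st{Theorem 4}{Let $\g=\fa\oplus\fb$ be a vector direct sum of two subalgebras.
Define $\xi\in\g$ by $\kappa(\xi,X)=\tr\,({\rm pr}_\fa\ad X)$. Then $\ad\xi$ is
diagonalizable with rational eigenvalues. Let $\g^{+},\g^0,\g^{-}$ be the sums of its
eigenspaces with positive, zero and negative eigenvalues, and put
$\fa^0=\fa\cap\g^0$, $\fb^0=\fb\cap\g^0$. Then $\g^0=\fa^0\oplus\fb^0$ and
$$
\lim_{s\to+\infty}e^{s\ad\xi}\fa=\g^+\oplus\fa^0,\qquad
\lim_{s\to+\infty}e^{-s\ad\xi}\fb=\g^-\oplus\fb^0 .
$$}

{\bf Proof.} The $\g$-valued functions with $f(0)\in\fa$ and $f(1)\in\fb$ form an
acyclic Lie bundle. A direct check of (\ref{cen}) shows that its canonical connection
is
$$
d+\ad\xi\,\Big(\frac{du}{u}-\frac{du}{u-1}\Big).
$$
The monodromy $\exp(2\pi i\ad\xi)$ has finite order, which proves the first claim.

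In a flat frame, the stalk at $0$ is $t^{\ad\xi}(\fa+t\g[[t]])$. So (\ref{adm}) gives
$\fa\cap(\g^-\oplus\g^0)=\fa^0$. Likewise $\fb\cap(\g^+\oplus\g^0)=\fb^0$. Hence
$$
\dim\g=\dim\fa+\dim\fb\le\dim\g^++\dim\g^-+\dim\fa^0+\dim\fb^0\le\dim\g .
$$
Equality holds throughout. So $\g^0=\fa^0\oplus\fb^0$, and $\fa$ and $\fb$ project
onto $\g^+$ and $\g^-$ with the kernels $\fa^0$ and $\fb^0$. This gives the two
limits. $\blacksquare$

\hd{Example 2} Non-standard admissible orders cannot be listed in general. Let
$\g=sl_{2k}$, $\sigma=1$, and let $\fa$ be the upper right $k\times k$ block. View a
tensor $\varphi=\sum X_j\otimes Y_j\in\fa\otimes\fa$ as the operator
$X\mapsto\sum\kappa(Y_j,X)X_j$. It vanishes on $\fa$ and on $[\fa,\g]$, so
$$
L=(t+\varphi)\,\g[[t]]
$$
is an order. It satisfies (\ref{adm}) with $\m=0$. It is centered because
$\tr\,(\varphi\ad X)=\kappa(\sum[X_j,Y_j],X)=0$. With $p=1$, Theorem 1 gives a pencil
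for each $\varphi$, and two such pencils are isomorphic only if the tensors are
conjugate. Their isomorphism classes depend on at least $k^4-4k^2+1$ parameters. All
of them contract to the standard pencil $[\cdot,\cdot]_u=(u-u_1)[\cdot,\cdot]_2$.

\hd{Remark 2} By \cite{A}, every non-degenerate solution of the generalized classical
Yang--Baxter equation with values in a simple Lie algebra comes from an acyclic sheaf
of Lie algebras on a projective curve. Its direct image under a generic finite map to
$\PP$ is an acyclic Lie bundle. Theorems 1 and 2 therefore apply to all these
solutions, with no assumption of skew-symmetry or of invariance under a Cartan
subalgebra.

\end{document}
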